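\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Complete solutions of the Hamilton-Jacobi equation and smoothly integrable geodesic flows on all closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Kozlov, a geodesic flow on a closed surface of genus at least two is never analytically integrable. In this paper we show that the obstruction disappears in the smooth category. Every closed surface has a $C^{\infty}$ Riemannian metric whose geodesic flow admits a $C^{\infty}$ first integral, independent of the energy on an open and dense set. With this standard meaning of integrability, that answers a question of Bangert. The flows have positive topological entropy, also on the sphere and on the torus. We do not construct the integral directly. We construct complete solutions of the Hamilton-Jacobi equation, for infinitely many different fibrations, whose images fill a dense set, and we find a metric for which all of them exist. The integral then comes from the duality between complete solutions and first integrals.
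\end{abstract}

\section{Introduction}

Let $Q$ be a closed connected surface with a Riemannian metric, and let $H:T^{\ast}Q\rightarrow\mathbb{R}$ be the kinetic energy. The geodesic flow is \emph{(smoothly) completely integrable} if there is a $C^{\infty}$ function $F$ on $T^{\ast}Q$ such that
\[
\{H,F\}=0,\qquad dH\wedge dF\neq0\ \text{ on an open and dense set}
\]
(see for example \cite{jov}). The classical examples, such as surfaces of revolution, ellipsoids and Liouville tori, have genus zero or one.

Kozlov \cite{koz} proved that a surface of genus at least two has no such flow if the metric and $F$ are real-analytic. The same is true for integrals which are polynomial in the momenta \cite{kol}, and for smooth integrals whose singular set is tame in one of several senses \cite{bia,tai}. Related hypotheses force the topological entropy to vanish \cite{pat}, and for analytic integrals this was recently extended to every dimension \cite{llz}.

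Smooth integrals are known to be more flexible in dimension at least three. Butler \cite{but} found integrable geodesic flows on nilmanifolds, and Bolsinov and Taimanov \cite{bt} found one with positive topological entropy on a solvmanifold. Both examples rely on a fibration of the configuration space by tori, which a surface of higher genus does not have. Whether such a surface carries a smoothly integrable geodesic flow has remained open. The question appears in \cite[Section 10]{bm}, where it is attributed to Bangert.

\bigskip

The contribution of this paper is an affirmative answer: \emph{every closed surface has a smooth metric whose geodesic flow is completely integrable and has positive topological entropy} (Theorem \ref{main}). The set where $dH\wedge dF\neq0$ is open and dense. Some authors also ask it to have full measure, and we do not obtain that.

We phrase our construction in the language of Grillo and Padr\'{o}n \cite{gp}. They attach a Hamilton-Jacobi equation (HJE) to any fibration of the phase space, they show that its complete solutions are dual to first integrals, and they study integrability on the side of the complete solutions. This suits our problem, because the theorems above exclude any integral given by a reasonable formula, while each complete solution can be very simple. We describe the geodesic flow by the transition maps between a few explicit complete solutions, and we treat these maps as the unknowns. We modify them infinitely many times, each time creating a thin family of invariant tori, an \emph{island}, through a prescribed open set. Three things are needed.

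\begin{enumerate}
\item The modified maps must come from a smooth Riemannian metric.

\item Any open set which misses the existing islands must be crossed by a closed geodesic that can be made degenerate.

\item When this geodesic is opened into an island, the remaining dynamics must stay under control, so that the process can be repeated.
\end{enumerate}

Several tools are borrowed. Hyperbolic surfaces with rotationally symmetric caps were used by Donnay \cite{don} and by Burns and Gerber \cite{bg}, and our cone estimates follow Wojtkowski \cite{woj}. A single island bounded by separatrices inside a hyperbolic region goes back to Przytycki \cite{prz} (see also \cite{liv}). That slow motion amplifies small perturbations is the mechanism of Turaev \cite{tur}. For item 1 we adapt the Nash-Moser construction of Zoll metrics, due to Guillemin \cite{gui} and developed in \cite{amn}, together with the Finsler realization of lens maps of Burago and Ivanov \cite{bi}. The main new points are the selection of one orbit by three consecutive reflections, and the induction that gives items 2 and 3.

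\bigskip

The paper is organized as follows. In Section \ref{S2} we reduce the problem to the construction of complete solutions, and we introduce a basic metric and its transition maps. In Section \ref{S3} we define two kinds of modifications of these maps and realize them by metrics. Section \ref{S4} contains the inductive hypothesis and its consequences. In Section \ref{S5} we create a new island while preserving that hypothesis, and in Section \ref{S6} we prove the main theorem.

\bigskip

\noindent We assume familiarity with elementary hyperbolic and symplectic geometry, and with the terminology of \cite{ham} on tame maps. Smooth always means $C^{\infty}$. The numerical constants have no special meaning, and are fixed only to make the estimates easy to check.

\section{Complete solutions on a capped hyperbolic surface}

\label{S2}

In this section we state the form of the duality that we need. Then we define the basic metric and express its geodesic flow in terms of complete solutions.

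\subsection{From complete solutions to a global first integral}

Let $X$ be a vector field on a manifold $M$, and $\Pi:W\rightarrow N$ a fibration of an open set $W\subset M$. A \emph{complete solution of the} $\Pi$-\emph{HJE} \cite{gp} is a surjective local diffeomorphism $\Sigma:N\times\Lambda\rightarrow W$ such that each $\Sigma(\cdot,\lambda)$ is a section of $\Pi$ whose image is tangent to $X$.

\begin{definition}
A complete solution is \textbf{compact} if it is a diffeomorphism, $N$ is a closed manifold and $\dim\Lambda>0$.
\end{definition}

By Ehresmann's theorem, if a first integral is a proper submersion from an open set $W$ onto a manifold of positive dimension, then $W$ is covered by images of compact complete solutions. In the other direction we have the following variant of the gluing argument in \cite{bj}.

\begin{proposition}
\label{dual}If $M$ is compact and the images of the compact complete solutions cover a dense subset, then $X$ has a smooth first integral whose differential is nonzero on an open and dense set.
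\end{proposition}

\emph{Proof.} Let $\Sigma$ be a compact complete solution and $p_{\Lambda}$ the projection onto $\Lambda$. For $\beta\in C_{c}^{\infty}(\Lambda)$, the function $\beta\circ p_{\Lambda}\circ\Sigma^{-1}$ has compact support, and extends by zero to a first integral on $M$. So, in the Fr\'{e}chet space of smooth first integrals, those which are constant on a given nonempty open set form a proper closed subspace. By Baire's theorem, some first integral is nonconstant on every member of a countable basis of connected open sets.\ \ \ $\square$

\subsection{The basic metric}

Take the barycentric subdivision of a triangulation of $Q$. Let $B$ be the barycenter of an original triangle, and $A,C$ two vertices of that triangle. Then $B$ has degree $6$, $AB$ and $BC$ are edges, and $AC$ is not.

Make each triangle of the subdivision an ideal triangle of curvature $-4$, and glue without shear. In the universal cover of the punctured surface we obtain the Farey tessellation. Around a vertex $j$ of degree $n_{j}$ the metric is
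\begin{equation}
\rho(y)^{2}\,(d\theta^{2}+dy^{2}),\qquad\theta\in\mathbb{R}/n_{j}\mathbb{Z}, \label{met}
\end{equation}
with $\rho=1/(2y)$. The edges are the lines on which $\theta$ is an integer, the \emph{foot} of the edge. At $A,B,C$ we use compatible orientations, chosen so that $AB$ has foot $0$ at both ends, and $BC$ has foot $2$ at $B$ and $0$ at $C$.

We now close every cusp by changing $\rho$. Put
\[
b=10^{-3},\qquad a=b/4,\qquad v=\rho^{2}-a^{2},
\]
\[
m(v)=\tfrac{1}{4}(v+a^{2})^{-3/2}+m_{1}(v),\qquad m_{1}(v)=\frac{\chi_{0}(v)}{v\log^{2}v},
\]
where $\chi_{0}$ is smooth, non-increasing, equal to $1$ near $0$ and to $0$ for $v\geq a^{2}/2$. Let $\rho$ decrease according to $dy=-m(v)\,dv$. This gives $\rho=1/(2y)$ as long as $\rho\geq b/2$, and $\rho$ reaches $a$ at a finite height, the \emph{neck}. Just after the neck let $dy=m(v)\,dv$. Then continue with $\rho^{\prime}>0$, so that
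\[
\rho(y)=\rho_{2}/\cosh\left(2\pi(y-y_{2})/n_{j}\right)
\]
on a neighborhood of some $[y_{1},\infty)$ with $y_{1}<y_{2}$. After adding the vertex, $Z=\{y\geq y_{1}\}$ is a disc in a round sphere. It is larger than a hemisphere, and its equator is $y=y_{2}$. We call $\{y\geq1/(2b)\}$ the \emph{cap} at $j$.

\begin{remark}
\label{flat}Suppose that on each side of the neck $|dy/dv|=\gamma(v)/(v\log^{2}v)$, where $\gamma\geq1/2$ and every $(v\partial_{v})^{i}\gamma$, $i\geq0$, is bounded. By induction, $|d^{i}v/dy^{i}|\leq\mathrm{const}\cdot v|\log v|^{2i}$. So $v(y)$ is smooth, and flat at the neck. In particular, the basic metric is smooth.
\end{remark}

\subsection{Passages and links}

For a metric (\ref{met}), the closed $1$-forms $c\,d\theta\pm\sqrt{\rho^{2}-c^{2}}\,dy$ have norm one. They give two complete solutions of the HJE on the unit cotangent bundle, with parameter $c$. The derivatives of their primitives with respect to $c$ (up to sign, the linearizing map of \cite{gp}) are
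\[
\xi=\theta-\int_{0}^{y}\frac{c\,dy}{\sqrt{\rho^{2}-c^{2}}},\qquad\eta=\theta+\int_{0}^{y}\frac{c\,dy}{\sqrt{\rho^{2}-c^{2}}}.
\]
Along a geodesic, $(\xi,c)$ is constant while $y$ increases, and $(\eta,c)$ is constant while $y$ decreases. We use $(\xi,c)$ as coordinates for the \emph{entrances} to a cap and $(\eta,c)$ for the \emph{exits}, with $|c|\leq b$. A tangency to the boundary counts as both. Geometrically, $\xi$ is the initial endpoint of the incoming hyperbolic geodesic, and $\eta$ is the final endpoint of the outgoing one.

The entrances form a finite union $\mathcal{A}$ of closed annuli. All the transition maps preserve the area forms $d\xi\wedge dc$ and $d\eta\wedge dc$. Time reversal turns the exit $(\eta,c)$ into the entrance $(\eta,-c)$.

An orbit which enters with $|c|=a$ is asymptotic to the neck, and we say that it is \emph{absorbed}. One which exits with $|c|=a$ is \emph{emitted}. Any other entrance starts a \emph{passage}, which we identify with its entrance point. It is a \emph{reflection} if $|c|>a$ and a \emph{transit} if $|c|<a$, and it is \emph{deep} if $|c|$ is close to $a$. The \emph{passage map} is
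\[
S(\xi,c)=(\xi+\Phi(c),c),
\]
where, for reflections and for transits respectively,
\begin{equation}
\Phi(c)=2c\int_{c^{2}-a^{2}}^{\infty}\frac{m(v)\,dv}{\sqrt{v-(c^{2}-a^{2})}},\qquad\Phi(c)=\frac{n_{j}}{2}+2c\int_{0}^{y_{2}}\frac{dy}{\sqrt{\rho^{2}-c^{2}}}. \label{phi}
\end{equation}
In the first formula, the first summand of $m$ contributes $1/c$. Since $m_{1}+2c^{2}m_{1}^{\prime}\leq0$, we get $\Phi^{\prime}\leq-c^{-2}$. In the second one, $\Phi^{\prime}\geq2\int_{0}^{1/(2b)}2y\,dy$. Hence
\begin{equation}
\Phi^{\prime}<-10^{5}\ \text{ for reflections},\qquad\Phi^{\prime}>10^{5}\ \text{ for transits}. \label{twist}
\end{equation}
Both $|\Phi|$ and $|\Phi^{\prime}|$ tend to infinity as $|c|\rightarrow a$. This follows from monotone convergence for transits, and from Eq. (\ref{asym}) below for reflections.

The arc from an exit $(\eta,c)$ to the next entrance $(\xi^{\prime},c^{\prime})$ is a \emph{link}. We denote the components of tangent vectors by dots, and their \emph{slopes} by $\sigma=\dot{\xi}/\dot{c}$ at entrances and $\tau=\dot{\eta}/\dot{c}$ at exits. Slopes belong to the projective line, whose orientation is preserved by all our maps.

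\begin{lemma}
\label{link}Up to a simultaneous change of sign of $(\xi^{\prime},c^{\prime})$, every link is given by
\begin{equation}
\eta=\theta_{0}-c^{\prime}f_{k}(cc^{\prime}),\qquad\xi^{\prime}=\theta_{0}^{\prime}+c\,f_{k}(cc^{\prime}),\qquad f_{k}(u)=\frac{2k}{1+\sqrt{1+4ku}}. \label{lk}
\end{equation}
Either $0<k\leq1/4$, or $k=1$ and $\theta_{0},\theta_{0}^{\prime}$ are the feet of an edge, in which case we speak of an \textbf{edge link}. For every edge there is an edge link with any $|c|,|c^{\prime}|\leq b/2$. The linearization of (\ref{lk}) is
\begin{equation}
\dot{\eta}=\alpha\dot{c}-\kappa\dot{c}^{\prime},\quad\dot{\xi}^{\prime}=\kappa\dot{c}-\alpha^{\prime}\dot{c}^{\prime},\qquad\text{so that}\qquad\sigma^{\prime}=\frac{\kappa^{2}}{\alpha-\tau}-\alpha^{\prime}, \label{lin}
\end{equation}
and $|\alpha|$, $|\alpha^{\prime}|$ and $|\kappa/k-1|$ are less than $10^{-5}$.
\end{lemma}

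\emph{Proof.} Lift the link so that the first vertex is at $\infty$. The second one is at a rational $\theta_{0}$, with denominator $l$ say, and $l=1$ corresponds to an edge. Up to orientation, the coordinate at the second vertex is $\zeta\mapsto\theta_{0}^{\prime}-k/(\zeta-\theta_{0})$, with $k=l^{-2}$. The geodesic has endpoints $\eta-1/c$ and $\eta$. Their images differ by $1/c^{\prime}$, so $Y=\eta-\theta_{0}$ satisfies $kc^{\prime}=Y(cY-1)$. Since the second cap is met after the first one, $\theta_{0}$ is closer to $\eta$ than to $\eta-1/c$, and $Y$ is the root of smaller modulus. This gives (\ref{lk}), also for $cc^{\prime}=0$ by continuity. For $k=1$ and $|c|,|c^{\prime}|\leq b/2$, the arc stays within distance $1$ of the edge, and so it meets no other cap. Finally, $\kappa=k/\sqrt{1+4kcc^{\prime}}$, $\alpha=-c^{\prime2}f_{k}^{\prime}$ and $\alpha^{\prime}=-c^{2}f_{k}^{\prime}$.\ \ \ $\square$

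\section{From passage maps to metrics}

\label{S3}

The links will never be changed. In this section we introduce two ways of changing the passage maps, and we show that infinitely many such changes can be realized by one smooth metric.

\subsection{Dips}

As $\epsilon\rightarrow0$, the function $\epsilon\log^{2}\epsilon\;m_{1}(\epsilon u)$ tends to $1/u$ with all its derivatives. On any half-line $u\geq u_{0}>0$, each of them is bounded by $\mathrm{const}\cdot u^{-3/4}$. So (\ref{phi}) and dominated convergence give, as $e\rightarrow0$,
\begin{equation}
\frac{\Phi(a+et)}{M_{e}}\rightarrow t^{-1/2}\ \text{ in }C_{loc}^{\infty}(0,\infty),\qquad M_{e}:=\frac{2\pi a}{\sqrt{2ae}\,\log^{2}e}. \label{asym}
\end{equation}
Write
\[
c_{e}=a+e,\qquad\delta=(e^{3}/M_{e})^{1/2},
\]
and note that $\delta/e\rightarrow0$.

Fix a smooth function $\omega$, supported in an interval of length $10^{-4}$ around $1$, with $|\omega^{\prime}|\leq1$. We choose it so that $t^{-1/2}+\omega(t)$ has negative derivative for $t\neq1$, and equals $1-(t-1)^{3}$ near $1$. Fix also a cutoff $\chi_{1}$, equal to $1$ near $1$ and supported where the last equality holds.

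\begin{definition}
A \textbf{dip} of depth $e$, phase $\vartheta$ and coefficients $d,\lambda$ is the replacement of $\Phi$, for $c=a+et$, by
\[
\tilde{\Phi}=(1-\chi_{1}(t))\left(\Phi+M_{e}\,\omega(t)\right)+\chi_{1}(t)\left(\vartheta-d(c-c_{e})-\lambda(c-c_{e})^{2}-\delta^{-2}(c-c_{e})^{3}\right),
\]
extended as an odd function to $c<-a$. The phase is a class modulo $n_{j}$, and we use a representative within $n_{j}$ of $M_{e}$.
\end{definition}

If $d$ and $\lambda$ stay bounded, then
\begin{equation}
(\tilde{\Phi}-\Phi)(a+et)/M_{e}\rightarrow\omega(t)\quad\text{in }C^{\infty}. \label{dipconv}
\end{equation}
Thus a dip lowers the very large twist $|\Phi^{\prime}|$ to a prescribed value $d$, at the single value $|c|=c_{e}$.

\begin{proposition}
\label{abel}Consider a finite or infinite sequence of dips at a vertex. If each depth $e_{n}$ is small enough, in terms of $n$, of the previous depths and of a bound for its coefficients, then the dips are produced by a smooth change of $\rho$ near the neck. The motion of the geodesics with $|c|<a$ between the boundary of the cap and $\partial Z$ has the same transition maps as before.
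\end{proposition}

\emph{Proof.} For one dip put $\Delta(h)=(\tilde{\Phi}-\Phi)/(2c)$, where $h=c^{2}-a^{2}$. By Abel's inversion formula,
\[
\mu(v):=-\frac{1}{\pi}\int_{v}^{\infty}\frac{\Delta^{\prime}(h)\,dh}{\sqrt{h-v}}\qquad\text{satisfies}\qquad\int_{h}^{\infty}\frac{\mu(v)\,dv}{\sqrt{v-h}}=\Delta(h).
\]
Let $t=v/(2ae)$. The function $2ae\log^{2}e\;\mu$ vanishes for $t\geq2$. By (\ref{dipconv}), it converges in $C^{\infty}[0,2]$ to $-\int_{t}^{\infty}\omega^{\prime}(s)(s-t)^{-1/2}ds$, whose modulus is at most $0.02$. Let $\mu_{n}$ correspond to the $n$-th dip. If $e_{n}$ is small enough,
\[
\left|(v\partial_{v})^{i}\left(v\log^{2}v\;\mu_{n}\right)\right|\leq L_{i}\,t^{1/2}\qquad(i\leq n),
\]
with $L_{0}=1/6$ and each $L_{i}$ independent of $n$. For $i>n$ the left side is still bounded. Take also $e_{n+1}\leq e_{n}/10$. Summing geometric series, $\mu_{\ast}=\sum\mu_{n}$ satisfies $|v\log^{2}v\;\mu_{\ast}|\leq1/2$, and all the $v\partial_{v}$-derivatives of this product are bounded.

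Now replace $m$ by $m+\mu_{\ast}$ before the neck, and by $m-\mu_{\ast}$ after it. The new profile is smooth by Remark \ref{flat}, and it has the required reflections by (\ref{phi}). The sum of the two densities has not changed. So neither has the length of the collar in the variable $y$, nor the integral of $(\rho^{2}-c^{2})^{-1/2}$ across it for $|c|<a$.\ \ \ $\square$

\bigskip

The compensation between the two sides of the neck is the classical device behind Zoll surfaces of revolution \cite{bes}.

\subsection{A conformal correction to a Zoll metric}

We use the Nash-Moser theorem in the following form \cite[Theorems III.1.1.1 and III.1.1.3]{ham}. \emph{Let $\mathcal{P}$ be a smooth tame map from an open subset of a tame Fr\'{e}chet space to another such space. If its derivatives have a smooth tame family of inverses (resp. right inverses), then $\mathcal{P}$ has, around each point, a smooth tame local inverse (resp. right inverse).} Compositions, nonlinear differential operators, integration along compact fibers and inversion of diffeomorphisms are smooth tame. The linear estimates will come from the next lemma.

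\begin{lemma}
\label{tame}Let $\mathcal{H}_{0},\mathcal{H}_{1}$ be closed $SO(3)$-invariant subspaces of Sobolev spaces, possibly anisotropic, on $S^{2}$ or $SO(3)$, with invariant norms. Let $A_{k}:\mathcal{H}_{0}\rightarrow\mathcal{H}_{1}$ depend linearly and equivariantly on a smooth function $k$ on a compact $SO(3)$-manifold, with $\Vert A_{k}\Vert\leq\mathrm{const}\Vert k\Vert_{C^{l}}$ for some $l$. If $A_{k_{0}}$ is invertible, then $(k,w)\mapsto A_{k}^{-1}w$ is a smooth tame map between spaces of smooth functions, for $k$ near $k_{0}$.
\end{lemma}

\emph{Proof.} The inverses exist and are uniformly bounded, by a Neumann series. Let $h=A_{k}^{-1}w$. For $R\in SO(3)$ near the identity, $Rh=A_{Rk}^{-1}Rw$ depends smoothly on $R$, so $h$ is smooth. Every infinitesimal rotation $Y$ gives $A_{k}Yh=Yw-A_{Yk}h$. If $\Vert\cdot\Vert_{n}$ is the norm involving up to $n$ such derivatives, then
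\[
\Vert h\Vert_{n}\leq\mathrm{const}\Big(\Vert w\Vert_{n}+\sum_{i=1}^{n}\Vert k\Vert_{C^{l+i}}\Vert h\Vert_{n-i}\Big).
\]
Induction and interpolation yield $\Vert h\Vert_{n}\leq\mathrm{const}\,(\Vert w\Vert_{n}+\Vert k\Vert_{C^{l+n}}\Vert w\Vert_{0})$. Continuity, smoothness and the tameness of the derivatives follow from $A_{k}^{-1}-A_{k^{\prime}}^{-1}=A_{k}^{-1}A_{k^{\prime}-k}A_{k^{\prime}}^{-1}$.\ \ \ $\square$

\begin{proposition}
\label{zoll}Let $Z\subset S^{2}$ contain a closed hemisphere in its interior. For every reversible Finsler metric $\mathsf{F}$ which is $C^{\infty}$-close to the round one, there is a $C^{\infty}$-small function $\phi$, supported in the interior of $Z$, such that all the geodesics of $e^{\phi}\mathsf{F}$ are closed. They form a smooth family $\Gamma_{\nu}$, $\nu\in S^{2}$, close to the family of oriented great circles.
\end{proposition}

\emph{Proof.} Identify $SO(3)$ with the orthonormal pairs $(\nu,x)$. A small function $f$ on $SO(3)$ defines the curves
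\[
\Gamma_{\nu}:x\in\nu^{\perp}\cap S^{2}\longmapsto x\cos f(\nu,x)+\nu\sin f(\nu,x).
\]
We require that, on each circle $\nu^{\perp}\cap S^{2}$, the function $f$ have no first harmonics, and the Euler-Lagrange expression of the $\mathsf{F}$-length have only first harmonics. The linearization of this equation is a second order operator along the circles, followed by the projection that removes the first harmonics. At the round metric it is $-(\partial^{2}+1)$. This is invertible from the functions with two $L^{2}$ derivatives along the circles to $L^{2}$, both without first harmonics. By Lemma \ref{tame} and the Nash-Moser theorem, there is a unique small solution $f$, smooth tame in $\mathsf{F}$. By uniqueness, $\Gamma_{-\nu}$ is the reverse of $\Gamma_{\nu}$. So the length $\mathcal{L}(\mathsf{F})(\nu)$ of $\Gamma_{\nu}$ is an even function of $\nu$.

The map sending $(\nu,x)$ to the tangent direction of $\Gamma_{\nu}$ is close to a diffeomorphism onto the circle bundle of $S^{2}$, and so it is one. If $\mathcal{L}(\mathsf{F})$ is constant, the Euler-Lagrange expression is orthogonal to the two variations obtained by moving $\nu$. These are close to a basis of first harmonics, so the expression vanishes. In that case the curves $\Gamma_{\nu}$ are exactly the geodesics.

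Choose $\chi$ supported in the interior of $Z$, with $\chi(x)+\chi(-x)=1$. It remains to solve $\mathcal{L}(e^{\chi\psi}\mathsf{F})=2\pi$ for $\psi$. By the Nash-Moser theorem for $(\mathsf{F},\psi)\mapsto(\mathsf{F},\mathcal{L}(e^{\chi\psi}\mathsf{F}))$, it is enough to find smooth tame right inverses, on even functions, of the derivative in $\psi$. The variation of $f$ has no first harmonics and does not contribute, so this derivative is
\[
I\dot{\psi}(\nu)=\int_{\Gamma_{\nu}}\chi\dot{\psi}\,ds.
\]
For an even function $h$, let $I^{\prime}h(x)$ be the integral, over the circle of directions at $x$, of the value of $h$ at the curve with that direction. We shall invert $II^{\prime}$.

Let $\nu^{\prime}(\nu,x,r)$ label the curve which crosses $\Gamma_{\nu}$ at $\Gamma_{\nu}(x)$ with angle $r$. For the round metric, $\nu^{\prime}=\nu\cos r+(x\times\nu)\sin r$. In general $\nu^{\prime}=\pm\nu$ for $r=0,\pi$. So the component of $\nu^{\prime}$ orthogonal to $\nu$ is $\sin r$ times a smooth vector close to $x\times\nu$. It follows that $\nu^{\prime}=\nu\cos\tilde{r}+(\tilde{x}\times\nu)\sin\tilde{r}$, where $(\nu,x,r)\mapsto(\nu,\tilde{x},\tilde{r})$ is a diffeomorphism close to the identity, which preserves the sets $r=0$ and $r=\pi$. Changing variables,
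\[
II^{\prime}h(\nu)=\int_{\nu^{\perp}\cap S^{2}}\int_{0}^{\pi}k(\nu,x,r)\,h\left(\nu\cos r+(x\times\nu)\sin r\right)dr\,dx,
\]
with $k$ smooth, and smooth tame in $(\mathsf{F},\psi)$.

For any smooth $k$, the operator on the right has kernel $k/\sin r$ with respect to area. The singularities at $\pm\nu$ have degree $-1$, with coefficients smooth in polar coordinates. By the Calder\'{o}n-Zygmund-Mikhlin estimate \cite{mp}, such an operator maps $L^{2}$ to $H^{1}$ with norm at most $\mathrm{const}\Vert k\Vert_{C^{l}}$, for a fixed $l$. Let $A_{k}$ be this operator on even functions, followed by the projection onto even functions. At the round metric it is one half of the square of the Funk transform. Its eigenvalue in degree $2i$ is then $2\pi^{2}\binom{2i}{i}^{2}16^{-i}$, which is comparable to $1/(i+1)$. So it is an isomorphism from $L_{even}^{2}$ to $H_{even}^{1}$. By Lemma \ref{tame}, $I^{\prime}(II^{\prime})^{-1}$ is the required right inverse.\ \ \ $\square$

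\subsection{Local modifications and the realization theorem}

\begin{definition}
Let $O\subset\mathcal{A}\cap\{0<|c|<a\}$ be a small closed disc, and $G$ an area-preserving diffeomorphism supported in $O$. The related \textbf{local modification} replaces $S$ by $S\circ G$ on $O$. It also makes the change required by time reversal on the disc of reversed passages.
\end{definition}

\begin{theorem}
\label{real}Consider a finite or infinite sequence of dips and local modifications, where the discs and their reverses are pairwise disjoint. Assume that each dip is deep enough, as in Proposition \ref{abel}, and that each $G$ is $C^{\infty}$-close enough to the identity, in terms of its disc and of the previous choices. Then the resulting passage maps are those of a smooth metric on $Q$, which equals the basic one outside the regions $y>1/b$. Moreover, the unit vectors whose orbit has a passage, together with the images of the compact complete solutions, form a dense set.
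\end{theorem}

\emph{Proof.} The dips are given by Proposition \ref{abel}. Now consider one cap, and complete its disc $Z$ to a round sphere by adding a small disc $Z^{c}$. The local modifications prescribe a reversible change of the \emph{lens map} of $Z$, that is, the map from entering to exiting vectors.

We first realize the inverse of the prescribed map as the lens map of a Finsler metric on $Z^{c}$ (compare \cite{bi}). For the round metric, the lens maps of $Z$ and $Z^{c}$ are mutually inverse. An area-preserving map which is supported in a disc and close to the identity is the time-one map of a small compactly supported Hamiltonian $k(t,z)$, as one sees from its generating function. We apply this to $G^{-1}$. Take a flow box over the interior of $Z^{c}$ around the corresponding orbits, with symplectic coordinates $(t,\mathsf{e},z)$ in which the unit cotangent bundle is $\mathsf{e}=0$. Replace it by the hypersurface $\mathsf{e}+k(t,z)=0$, and make the symmetric change in the reversed box. The boxes are disjoint, and these changes converge in $C^{\infty}$ if they are successively small enough. The limit is the unit cotangent bundle of a reversible Finsler metric $\mathsf{F}$, which is round on $Z$ and as close to the round metric as we wish.

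Let $\phi$ be given by Proposition \ref{zoll}. Each closed geodesic of $e^{\phi}\mathsf{F}$ is $C^{2}$-close to a great circle, so it meets the strictly convex disc $Z^{c}$ in at most one arc. Hence the two lens maps are again mutually inverse, and the Riemannian metric $e^{\phi}\mathsf{F}|_{Z}$ has the prescribed one. It is round near $\partial Z$, and we put it in place of $Z$.

For the last claim, recall that the hyperbolic geodesics ending at a cusp are dense. So the vectors whose orbit has a passage are dense outside the caps. Inside a cap, discard the nowhere dense set of orbits which have $|c|=a$ or are tangent to $\partial Z$. The remaining orbits without a passage are of two kinds. Those that stay in the interior of $Z$ are curves $\Gamma_{\nu}$, and $\nu$ is a first integral. The others are trapped behind the neck and cross $\partial Z$ with $a<|c|<\rho(y_{1})$. The lens map is unchanged for them, so $c$, read outside $Z$, is a first integral. Both integrals are proper submersions.\ \ \ $\square$

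\section{Controlled systems}

\label{S4}

In this section we formulate the inductive hypothesis. It says that the dynamics is hyperbolic, except on the islands and during certain visits to a small set, and that each such visit behaves as a single link with small $k$. We deduce that the orbits joining two necks are dense outside the islands.

\subsection{Generations of dips}

A reflection is \emph{low} if $|\Phi^{\prime}|\leq2000$. Any other passage is \emph{high} if it maps $\{|\sigma|\leq20\}$ into $\{|\tau|>1000\}$. By (\ref{twist}), low passages occur only in dips. We always take the local modifications so small that all the transits are high. Then every passage is low or high.

\begin{definition}
\label{gen}A \textbf{generation} consists of three dips of the same depth $e$, at $A$, $B$ and $C$, such that:

\begin{enumerate}
\item $1.39\leq d_{j}\leq1.44$ for $j=A,B,C$;

\item $\vartheta_{B}=2-2c_{e}f_{1}(c_{e}^{2})$, and each of $\vartheta_{A},\vartheta_{C}$ is within $0.1$ of a nonzero integer class;

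\item $e$ is at most one tenth of $a$ and of all previous depths, $10^{7}\delta<e$, and the low passages of these dips satisfy $\left||c|-c_{e}\right|\leq30\delta$ and $\Phi^{\prime}\leq-1.35$, with $|\Phi(|c|)-\vartheta_{j}|<e/100$.
\end{enumerate}
\end{definition}

Condition 3 holds for all small $e$ if the coefficients $\lambda_{j}$ stay bounded. Indeed, where $\chi_{1}=1$ we have $-\tilde{\Phi}^{\prime}=d_{j}+2\lambda_{j}\delta x+3x^{2}$, with $x=(c-c_{e})/\delta$. On the rest of the dip $-\tilde{\Phi}^{\prime}\geq\mathrm{const}\cdot M_{e}/e$, by (\ref{asym}) and (\ref{dipconv}).

A \emph{system} will be the geodesic flow given by Theorem \ref{real} for finitely many generations and local modifications. A \emph{triple} is a sequence of three consecutive low passages joined by two edge links. The phases in Definition \ref{gen} make triples very rare.

\begin{lemma}
\label{triple}Up to time reversal, a triple visits $A,B,C$ in this order, with $c>0$, and its three passages belong to the same generation.
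\end{lemma}

\emph{Proof.} Let $c_{-},c_{0},c_{+}$ be the three values of $c$. Reversing time, assume $c_{0}>0$, and let $e$ be the depth of the middle dip. By (\ref{lk}),
\[
\Phi(c_{0})\equiv(\text{outgoing foot})-(\text{incoming foot})-c_{-}f_{1}(c_{-}c_{0})-c_{+}f_{1}(c_{+}c_{0}).
\]
If the middle vertex were $A$ or $C$, both edges would lead to $B$ and the feet would cancel. This contradicts the condition on the phase. So it is $B$. The difference of the feet is $0$ or $\pm2$ modulo $6$. It must be $2$, so the order is $A,B,C$.

The derivative of $cf_{1}(cc_{0})$ in $c$ is within $10^{-5}$ of $1$, and its derivative in $c_{0}$ is less than $10^{-5}$ in modulus. Comparing with $\vartheta_{B}$, we get
\[
|\kappa_{-}(c_{-}-c_{e})+\kappa_{+}(c_{+}-c_{e})|<e/50,\qquad|\kappa_{\pm}-1|<10^{-5}.
\]
If $c_{\pm}<0$, then $c_{\pm}-c_{e}<-2a$. Otherwise this difference lies in $[8e,a/5]$ for an earlier generation, in $[-e,-0.8e]$ for a later one, and in $[-e/100,e/100]$ for the same one. The inequality forces the last case for both signs.\ \ \ $\square$

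\subsection{Definition and basic properties}

Put
\[
J=[-20,-10],\qquad q=\xi+15c.
\]
A tangent vector at a passage \emph{advances} if $\sigma\notin J$ and the positively oriented arc of slopes from $-20$ to $\sigma$ is carried, at the next entrance (if any), to an arc disjoint from $J$. This plays the role of the absence of focal points. In particular, $\dot{q}\neq0$ for such a vector.

An \emph{island} is the set of passages of the orbits through a closed topological disc in $\mathcal{A}$ with the following property. The first return map to the disc is smooth, and it preserves a smooth function whose level sets in the interior are one point and regular circles. The orbits through these circles form invariant tori, so they lie in images of compact complete solutions.

\begin{definition}
A system is \textbf{controlled} if there are a compact set $K\subset\mathcal{A}\cap\{|c|\neq a\}$ and a finite union of islands $E\subset K$ with the properties below. Passages in $K$ are called \textbf{hidden} and the others \textbf{visible}. A \textbf{run} is a maximal sequence of consecutive hidden passages which starts after some exit.

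\begin{description}
\item[C1] $K$ is covered by finitely many discs whose diameters add up to less than $10^{-5}$. Every hidden passage is eventually followed by a passage with $|c|<b/2$. The points of $K\setminus E$ whose later passages are all hidden form a meagre set.

\item[C2] The three passages of every triple are hidden.

\item[C3] Let a nonzero vector have $|\tau|\geq0.3$ at the exit preceding a run. Then it advances at every passage of the run. If the run is finite, $|\sigma|\leq0.3$ at the following entrance. If it is infinite, $|\dot{q}|\rightarrow\infty$.
\end{description}
\end{definition}

The basic metric is controlled, with $K=E=\emptyset$.

We shall use the quadratic forms of \cite{woj}. If $v_{1},v_{2}$ span a parallelogram of unit area, the cone $\mathcal{C}=\{s_{1}v_{1}+s_{2}v_{2}:s_{1}s_{2}\geq0\}$ has the form $[s_{1}v_{1}+s_{2}v_{2}]=s_{1}s_{2}$. Let an area-preserving linear map $T$ send one cone into another. Up to sign, its matrix in such bases is nonnegative, and so
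\begin{equation}
[Tv]\geq(T_{11}T_{22}+T_{12}T_{21})\,[v]\geq[v],\qquad v\in\mathcal{C}. \label{woj}
\end{equation}

\begin{proposition}
\label{cone}In a controlled system, let a nonzero vector have $|\tau|>100$ at an emission or at the exit of a visible passage. Then it advances at every later passage. It has $|\sigma|\leq4$ at every later entrance outside $K$, and $|\tau|\geq0.3$ at every later visible exit. If there are infinitely many later passages, $|\dot{q}|\rightarrow\infty$ along them.
\end{proposition}

\emph{Proof.} Call a visible low passage \emph{second} if it is reached by an edge link from a visible low passage, and \emph{first} otherwise. We assign cones to the visible passages as follows.
\[
\begin{array}
[c]{l|ccc}
& \text{entrance cone} & \text{its image lies in} & \text{exit cone}\\\hline
\text{high} & |\sigma|\leq4 & |\tau|\geq1000 & |\tau|\geq100\\
\text{first low} & |\sigma|\leq0.3 & |\tau|\geq1.05 & |\tau|\geq1.01\\
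\text{second low} & |\sigma|\leq1 & |\tau|\geq0.35 & |\tau|\geq0.3
\end{array}
\]
Each exit cone is carried into the next entrance cone. Indeed, by (\ref{lin}), a link with $k\leq1/4$ sends $\{|\tau|\geq0.3\}$ into $\{|\sigma|\leq0.3\}$. By C3, a finite run does the same. An edge link sends the three exit cones into $|\sigma|\leq0.3$, $|\sigma|\leq1$ and $|\sigma|\leq4$, respectively. In the last case a visible next passage is high, by C2.

This gives the bounds on the slopes. At a visible passage, the arc from $-20$ to $\sigma$ is sent into $\{|\tau|\geq0.3\}$, and any link sends this set into $\{|\sigma|\leq4\}$. So the vector advances there. At the hidden passages it advances by C3.

The form of the cone $\{|\tau|\geq t\}$ is $\frac{1}{2}(\dot{\eta}^{2}/t-t\dot{c}^{2})$. Replacing $t$ by $t_{0}<t$ multiplies it by at least $t/t_{0}$. By (\ref{woj}), the form of our vector therefore grows by a factor of at least $1.03$ at each visible passage. At a hidden passage, the last visible exit cone is sent into $\{|\dot{q}|\geq5|\dot{c}|\}$. So, at every passage, $\dot{q}^{2}$ is at least a fixed multiple of the form at the last visible exit. This proves the final claim if infinitely many passages are visible. Otherwise it is part of C3.\ \ \ $\square$

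\subsection{Density of the connections}

\begin{proposition}
\label{cut}In a controlled system, consider a horizontal arc (that is, with $c$ constant) which consists of emissions or of exits of visible passages. Then one of its orbits is absorbed.
\end{proposition}

\emph{Proof.} Parametrize the arc by $s\in[-1,1]$ and suppose that no orbit is absorbed.

We first find an interior parameter $s_{0}$ whose orbit has infinitely many later passages with $|c|<b/2$. By Baire's theorem, it is enough to exclude an interval on which no such passage starts after a given time. On a subinterval of it, all the orbits would be hyperbolic geodesics from some time on. By C1, the last passage with $|c|<b/2$, if there is one, is visible. So $\tau\neq0$ there by Proposition \ref{cone}, which means that the final endpoint in the universal cover varies with $s$. Then one of these geodesics ends at a cusp and enters a cap with $c=0$, a contradiction.

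Take one of these passages of $s_{0}$, and assume $c<a$. The case $c>a$ is symmetric. As long as it is transverse to the boundary of the cap, the entrance continues smoothly to a curve $(q(s),c(s))$. By Proposition \ref{cone}, $q$ is strictly monotone, and $dc/dq=1/(\sigma+15)\geq1/19$ outside $K$. We follow the curve in the direction of increasing $q$.

By C1, there is a segment of slope $1/20$ across the $(q,c)$-annulus which misses $K$ and passes at most $10^{-5}$ below the initial point. The curve cannot cross it downwards. It cannot reach $c=a$ either. Hence $|c|$ stays bounded away from $b$, and $q$ increases by less than $1$.

The entrance time also stays bounded. By the first variation formula, its differential is $c\,d\theta$, up to a bounded term from the initial arc. On the boundary of the cap $\theta-q$ is a function of $c$, so $c\,d\theta$ equals $c\,dq$ plus the differential of a bounded function of $c$. By compactness and transversality, the continuation therefore reaches $s=1$ or $s=-1$.

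It follows that infinitely many passages of $s_{0}$ continue over the same interval, $[-1,s_{0}]$ or $[s_{0},1]$, each with $\int|dq/ds|\,ds\leq1$. They remain distinct passages for every $s$. So the integrands tend pointwise to infinity by Proposition \ref{cone}, and this contradicts Fatou's lemma.\ \ \ $\square$

\bigskip

A \emph{connection} is an orbit which is both emitted and absorbed. By Proposition \ref{cone}, a horizontal vector at its emission arrives with $\dot{c}^{\prime}\neq0$. Hence the linearized map from emission to absorption has the form (\ref{lin}), with some coefficients $\kappa\neq0$, $\alpha$ and $\alpha^{\prime}$.

\begin{proposition}
\label{conn}In a controlled system, every nonempty open set $U\subset\mathcal{A}\setminus E$ contains a passage of a connection $o$ such that:

\begin{enumerate}
\item $o$ is emitted at $C$ and absorbed at $A$, both times with $c=a$. Its initial $\eta$ and its final $\xi$ are within $0.01$ of nonzero integer classes.

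\item Its first passage is a transit, deeper than all hidden or modified passages.

\item Its coefficients satisfy $0<\kappa_{o}<0.002$ and $|\alpha_{o}|,|\alpha_{o}^{\prime}|<0.002$.

\item Let $\mathcal{T}$ be the positively oriented closed arc of initial slopes that goes from $0.3$, through $\infty$, to the slope whose final image is $1$. Every vector with initial slope in $\mathcal{T}$ advances at all the passages of $o$. The corresponding statement holds for the reverse of $o$.
\end{enumerate}
\end{proposition}

\emph{Proof.} We may assume that $|c|\neq a,b$ on $U$. By C1, some orbit from $U$ reaches an entrance outside $K$. Either it is absorbed there, or we can apply Proposition \ref{cut} to a short horizontal arc through the corresponding exit. So some orbit through $U$ is absorbed. Take a short horizontal arc around its point of absorption, reverse time and apply Proposition \ref{cut} again. This gives a connection through $U$.

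Suppose that one connection is absorbed, and another one is emitted, at the same vertex and with the same $c=\pm a$. When we move the emission point of the first, its final value of $c$ crosses $\pm a$ transversally. On each side of that value $|\Phi|$ and $|\Phi^{\prime}|$ tend to infinity. So the following exit winds around the annulus, along a curve which converges in $C^{1}$ to the circle $c=\pm a$. The exits which are absorbed after following the second connection form a curve transverse to this circle. Thus there are connections arbitrarily close to the concatenation of the two. The passage at the junction can be made arbitrarily deep, and it can be either a reflection or a transit. As it gets deeper, the derivative $\partial c^{\prime}/\partial\eta=-1/\kappa$ of the composed map tends to infinity. By (\ref{twist}), its sign is opposite in the two cases.

By Lemma \ref{link}, every edge gives connections with any signs of $c$ at its ends. We attach a chain of them at each end of our connection, starting at $C$ with an edge other than $BC$, and ending at $A$ with an edge other than $AB$. We make the first junction a deep transit. We choose the last junction last, so deep and of such a type that $0<\kappa_{o}<0.002$. The first and last passages are high and visible. A horizontal vector leaves the last passage with $|\tau|>1000$, and so its final slope $-\alpha_{o}^{\prime}$ has modulus less than $0.002$. Reversing time gives the bound for $\alpha_{o}$. This proves 1 to 3.

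If $|\tau|\geq0.3$ initially, then $|\sigma|\leq4$ at the first passage, and 4 follows from Proposition \ref{cone}. Now let $\tau$ increase from $-0.3$ inside $\mathcal{T}$. All later slopes move in the positive direction. So the first failure of 4 would occur when the slope at some entrance reaches $-20$. This is not the final entrance, where the slope stays in $[-0.002,1]$. Then, for slightly smaller $\tau$, the arc from $-20$ to $\sigma$ at that passage is almost the whole projective line. Its image cannot miss $J$, a contradiction. The same argument applies to the reverse of $o$.\ \ \ $\square$

\section{The creation of an island}

\label{S5}

We first show how to open a degenerate fixed point of a map into an island, keeping an invariant cone field outside it. Then we use a generation of dips to close the connection of Proposition \ref{conn} into an orbit of that kind.

\subsection{The local problem}

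Write $z=(x,p)$. We recall the formal normal form of an area-preserving germ $P$ with linear part $(x+p,p)$ (see \cite{mos}). Since this map is unipotent, the Taylor series of $P$ is the time-one map of a formal Hamiltonian $p^{2}/2+O(|z|^{3})$. Conjugation by the time-one map of a homogeneous polynomial $W$ of degree $i\geq3$ changes the term of degree $i$ by $\pm p\,\partial_{x}W$. So every monomial other than $x^{i}$ can be removed. If $P$ is linear up to order $i-2$, then the coefficient of $x^{i-1}$ in $p\circ P$ is $-i$ times that of $x^{i}$ in the Hamiltonian.

\begin{lemma}
\label{open}Let $D$ be a closed disc centered at $0$, and $P$ an area-preserving embedding of a neighborhood of $D$, with $P(z)=(x+p,p)+O(|z|^{3})$. Suppose that on $D$ the entries of $DP$ satisfy $P_{11},P_{12}>0$ and $P_{21}\geq\gamma|z|^{2}$, with $\gamma>0$. Then, given a neighborhood of $0$, there are area-preserving maps $\tilde{P}$, equal to $P$ outside it and arbitrarily $C^{\infty}$-close to $P$, such that:

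\begin{enumerate}
\item $\tilde{P}$ has an invariant closed topological disc $E_{0}$ in that neighborhood. It preserves a smooth function on $E_{0}$ whose level sets in the interior are one point and regular circles.

\item For a function $u$ on the complement of $E_{0}$, uniformly as small as we wish, the cones $\{u\leq\dot{p}/\dot{x}\leq+\infty\}$ are carried into each other by $D\tilde{P}$ at all points of $D\setminus E_{0}$.

\item Along a forward (resp. backward) half-orbit contained in $D\setminus E_{0}$, every vector in the interior (resp. the exterior) of the cone has $|\dot{x}|\rightarrow\infty$. The points having such a half-orbit form a nowhere dense set.
\end{enumerate}
\end{lemma}

\emph{Proof.} Define the \emph{gain} of a function $u$ by
\[
\Delta_{u}=\frac{P_{21}+P_{22}u}{P_{11}+P_{12}u}-u\circ P.
\]
For small $u$, item 2 means that the gain is nonnegative. If $u=O(|z|^{2})$, then $\Delta_{u}=P_{21}+u-u\circ P+O(|z|^{4})$.

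By the normal form and Borel's lemma, applied to generating functions, there is an area-preserving germ $\Psi=\mathrm{id}+O(|z|^{3})$ such that $\Psi^{-1}P\Psi$ has the same Taylor series as the time-one map $\phi$ of some $p^{2}/2-V(x)$. Here $V=v_{4}x^{4}+O(x^{5})$, and $12v_{4}\geq\gamma$. The lower left entry of $D\phi$ is $12v_{4}\int_{0}^{1}(x+tp)^{2}dt+O(|z|^{3})$. So the slope $u_{1}=O(|z|^{2})$ of the direction $\Psi_{\ast}\partial_{x}$ has gain at least $\mathrm{const}\,|z|^{2}$ near $0$.

Since $|Pz|/|z|$ is bounded above and below, a slowly varying function of $\log|z|$ gives a cutoff $\chi$, equal to $1$ near $0$, with both its support and $\sup|\chi\circ P-\chi|$ as small as we wish. For $u_{2}=\chi u_{1}$ we have, near $0$,
\[
\Delta_{u_{2}}=\chi\Delta_{u_{1}}+(1-\chi)\Delta_{0}+(\chi-\chi\circ P)\,u_{1}\circ P+O(|z|^{4}).
\]
Thus $\Delta_{u_{2}}\geq\mathrm{const}\,|z|^{2}$ on $D$. Next, cut off at a small scale the flat difference between the generating functions of $P$ and $\Psi\phi\Psi^{-1}$. This change is $C^{\infty}$-small and preserves the Taylor series, so the bound on the gain persists. We may therefore assume that, on a ball $D_{0}$ and in the coordinates $\Psi$, we have $P=\phi$ and $u_{2}=0$.

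Write $V=\zeta^{4}$, with $\zeta$ a local coordinate on the $x$-axis, and put $V_{\epsilon}=(\zeta^{2}-\epsilon)^{2}$. Using a fixed cutoff inside $D_{0}$, change the Hamiltonian so that it equals $p^{2}/2-V_{\epsilon}$ along the orbits of length one through a smaller ball $D_{1}$. This defines $\tilde{P}$. Item 1 holds for this Hamiltonian on
\[
E_{0}=\{\zeta^{2}\leq\epsilon,\ p^{2}\leq2V_{\epsilon}\}.
\]
In the strip $\zeta^{2}\leq\epsilon$ of $D_{0}$, outside $E_{0}$, put $u=V_{\epsilon}^{\prime}/p$. Elsewhere put $u=u_{2}$. Then $u-u_{2}=O(\sqrt{\epsilon})$. So, for small $\epsilon$, the gain has a positive lower bound on $D\setminus D_{1}$.

Along the flow from $D_{1}$, slopes satisfy $dr/dt=V_{\epsilon}^{\prime\prime}-r^{2}$. The function $u$ is continuous along each orbit outside $E_{0}$. It solves this equation inside the strip. Outside the strip it is a subsolution, because there $V_{\epsilon}^{\prime\prime}\geq\mathrm{const}\,\zeta^{2}$ if $D_{0}$ is small. This proves 2.

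A half-orbit in $D\setminus E_{0}$ either leaves $D_{1}$ infinitely often, or converges from outside the strip to one of the saddles $\zeta=\pm\sqrt{\epsilon}$, $p=0$. In both cases the gain is infinitely often larger than a positive constant. At those times the factor in (\ref{woj}) is larger than a constant greater than $1$. The same factor applies to the inverse map and the complementary cones. The slopes of the iterated vectors are bounded, so $|\dot{x}|\rightarrow\infty$.

The points having such a half-orbit, in a given direction of time, form a closed subset of $D\setminus E_{0}$. If it contained a vertical segment, the iterates of the segment would be graphs over the $x$-axis inside $D$. Their widths would tend to infinity by Fatou's lemma, which is absurd.\ \ \ $\square$

\subsection{The inductive step}

\begin{theorem}
\label{step}Consider a controlled system, and a nonempty open set $U\subset\mathcal{A}\setminus E$. By adding one generation and one local modification, both away from $K$, we can obtain a controlled system with sets $\tilde{K}\supset K$ and $\tilde{E}\supset E$ such that $\tilde{E}\cap U\neq\emptyset$. The generation can be arbitrarily deep. The disc of the modification and its reverse can be disjoint from the previous discs, and the modification can be arbitrarily small in terms of its disc.
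\end{theorem}

\emph{Proof.} Let $o$ be given by Proposition \ref{conn}. From now on $o$ is fixed and $e$ is small. In particular, the new dips are deeper than the passages of $o$ and of $K$.

\smallskip

\emph{Step 1: a degenerate closed orbit.} Consider three \emph{legs}, each starting and ending with $c=c_{e}$: the edge link from $A$ to $B$, the edge link from $B$ to $C$, and the orbit segment from $C$ to $A$ close to $o$. The last one exists because $\kappa_{o}\neq0$. Let $\vartheta_{j}$ be the initial $\eta$ of the leg leaving $j$, minus the final $\xi$ of the leg arriving at $j$. These phases satisfy Definition \ref{gen}. With dips of these phases, the legs form a closed orbit $\Gamma$ through $U$.

By (\ref{lin}), the values $w_{j}$ of $\dot{c}$ for a tangent vector along $\Gamma$ satisfy
\[
\kappa_{-}w_{-}+\kappa_{+}w_{+}=(d_{j}+\alpha_{-}^{\prime}+\alpha_{+})\,w_{j}.
\]
The signs refer to the legs before and after $j$, and to their other ends. Take $d_{A}=d_{C}=\sqrt{2}$, and look for a periodic solution with $w_{B}=1$. The equations at $A$ and $C$ give $0.7<w_{A},w_{C}<0.715$. The equation at $B$ then defines $d_{B}\in(1.39,1.44)$. With this choice $\Gamma$ has a periodic tangent vector. Call its slopes $\sigma_{j}^{\ast}$ and $\tau_{j}^{\ast}$. Writing $\kappa_{o},\alpha_{o},\alpha_{o}^{\prime}$ also for the coefficients of the third leg, we have
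\begin{equation}
\sigma_{A}^{\ast}=\kappa_{o}w_{C}/w_{A}-\alpha_{o}^{\prime},\qquad|\sigma_{A}^{\ast}|<0.005,\qquad0<\sigma_{B}^{\ast},\sigma_{C}^{\ast}<1.5. \label{star}
\end{equation}
Also, $[-\infty,\tau_{C}^{\ast}]$ stays in a compact subset of the interior of $\mathcal{T}$, because $\tau_{C}^{\ast}<\alpha_{o}$ and $\sigma_{A}^{\ast}<0.005$.

\smallskip

\emph{Step 2: the rescaled return map.} Near the entrance $(\xi_{e},c_{e})$ of $\Gamma$ at $A$, use the coordinates
\[
x=(c-c_{e})/\delta,\qquad p=\beta\left(\sigma_{A}^{\ast}(c-c_{e})-(\xi-\xi_{e})\right)/\delta,
\]
with a constant $\beta>0$ to be fixed. Then $\dot{p}/\dot{x}=\beta(\sigma_{A}^{\ast}-\sigma)$. Let $P_{e}$ be the return map along $\Gamma$.

When we rescale by $\delta$ and let $e\rightarrow0$ with bounded $\lambda_{j}$, the maps along the legs converge to linear maps. The three passage maps converge to $(\xi,x_{j})\mapsto(\xi-d_{j}x_{j}-x_{j}^{3},x_{j})$, where $x_{j}$ is the rescaled value of $c$ at $j$. So $P_{e}$ converges in $C_{loc}^{\infty}$ to an odd polynomial map $P_{0}$. The functions $x_{A},x_{B}$ are global coordinates for the limit. Hence a fixed disc $D$ contains the first entrances of all the new triples with $c>0$.

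In the limit, the slope at one of the three entrances determines the next one by
\begin{equation}
\sigma\longmapsto\frac{\kappa^{2}}{\alpha+d_{j}+3x_{j}^{2}-\sigma}-\alpha^{\prime}. \label{ric}
\end{equation}
For $-\infty\leq\sigma\leq\sigma_{j}^{\ast}$ the denominator is positive, so $\dot{c}$ keeps its sign. The image increases with $\sigma$, decreases with $x_{j}^{2}$, and lies between $-\alpha^{\prime}$ and the next periodic slope. It follows that the entries of $DP_{0}$ satisfy the inequalities of Lemma \ref{open} on $D$. Since $DP_{e}(0)$ fixes $\partial_{x}$, we can choose $\beta$, converging as $e\rightarrow0$, so that $DP_{e}(0)(x,p)=(x+p,p)$.

Take $\lambda_{A}=\lambda_{C}=0$. The coefficient of $x^{2}$ in $p\circ P_{e}$ is $\delta(s_{e}+s_{e}^{\prime}\lambda_{B})$, where $s_{e}$ and $s_{e}^{\prime}$ converge. The limit of $s_{e}^{\prime}$ is nonzero, because the quadratic term at $B$ displaces points along $\partial_{\eta}$, which is transverse to the periodic vector. So a bounded $\lambda_{B}$ makes that coefficient vanish. This completes the choice of the generation.

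By the normal form, a cubic Hamiltonian of size $O(\delta)$ now conjugates $P_{e}$ to a map without quadratic terms. We include this change in the coordinates. The new map still converges to $P_{0}$, and the lower left entry of its derivative vanishes to second order at $0$. Hence it satisfies the hypotheses of Lemma \ref{open} for small $e$.

\smallskip

\emph{Step 3: the island and the hidden set.} Apply Lemma \ref{open}, and write $\tilde{P}=P_{e}\circ G$. Transport $G$ along $\Gamma$ to the first passage of the third leg, which is a transit. The passages of $o$ and of its reverse are all distinct, since these are different nonperiodic orbits. So the resulting local modification acts exactly once in each turn around $\Gamma$, and the new return map is $\tilde{P}$. By item 2 of Proposition \ref{conn}, its discs miss $K$ and the previous discs. The disc $E_{0}$ defines an island which meets $U$, and we add it to $E$.

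By Lemma \ref{triple}, every triple is old or belongs to the new generation. A new triple is within $O(\delta)$ of $\Gamma$ or of its reverse. So it is preceded and followed by a \emph{copy} of $o$ or of its reverse, that is, by an orbit segment close to it. Let $\tilde{K}$ consist of $K$, the passages of the new triples, and the passages of these copies. The two reflections at the ends of a copy are not included, unless they belong to a triple.

The set $\tilde{K}$ is compact and contains the new island. The added part lies within $O(\delta)$ of a bounded number of points. A forward orbit in $\tilde{K}$ either stays in $K$, where nothing has changed, or goes through new triples in every turn. So C1 follows from C1 for $K$ and item 3 of Lemma \ref{open}. Property C2 is clear.

\smallskip

\emph{Step 4: verification of C3.} A run without added passages is a run of the old system, and there is nothing to prove. Any other run has the form
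\[
\text{copy},\ \text{triple},\ \text{copy},\ \text{triple},\ \ldots,
\]
and either it is infinite or it ends with a copy. Indeed, the reflections at its ends are too deep to be in $K$. Such a run does not meet $E_{0}$. Below, $\varepsilon$ denotes errors that become arbitrarily small when we choose first $e$, and then $G$ and $u$, small enough.

Item 4 of Proposition \ref{conn} is an open condition on the compact arc $\mathcal{T}$, so it holds along the copies. (A copy may omit a passage of $o$ with $|c|=b$. This is harmless. At that passage the incoming arc of slopes misses $J$ and ends at $\sigma$, so it lies in the arc from $-20$ to $\sigma$.)

Suppose first that the run follows $\Gamma$. Take a vector with initial slope $|\tau|\geq0.3$. It advances along the first copy, and arrives at $A$ with
\[
|\sigma+\alpha_{o}^{\prime}|\leq\kappa_{o}^{2}/0.29+\varepsilon.
\]
By (\ref{star}) and $\kappa_{o}<0.002$, we get $\sigma\leq\sigma_{A}^{\ast}-\kappa_{o}/2$. So the vector is in the interior of the cone of Lemma \ref{open}, and it stays in the cone at all later entrances at $A$, including the one after the run. At those entrances, the cone and (\ref{ric}) give
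\[
-0.01\leq\sigma\leq\sigma_{A}^{\ast}+\varepsilon.
\]
In particular, $|\sigma|\leq0.3$ after a finite run.

By (\ref{ric}) again, in each triple the entrance slope at $j$ lies in $[-0.01,\sigma_{j}^{\ast}+\varepsilon]$. At $A$ and $B$, the arc from $-20$ to $\sigma$ is carried into $[-0.01,2]$. At $C$ it exits inside $[-\infty,\tau_{C}^{\ast}+\varepsilon]\subset\mathcal{T}$. So the vector advances in the triple and along the next copy.

If the run is infinite, $|\dot{x}|\rightarrow\infty$ by Lemma \ref{open}. The derivatives within one turn have bounded inverses, and the slopes avoid $J$. Hence $|\dot{q}|\rightarrow\infty$ along all the passages.

Suppose now that the run follows the reverse of $\Gamma$. This orbit has the same structure, with $A$ and $C$ exchanged. As before, after the first copy the slope is below the periodic slope by at least $\kappa_{o}/2$. By (\ref{ric}), at the exit from $A$ it is still below the periodic slope, by a positive amount independent of $e$. Time reversal changes the sign of slopes, so this says that the vector is in the exterior of the cone of Lemma \ref{open}. The exterior is invariant under $D\tilde{P}^{-1}$. So at every later exit from $A$ in the run, the slope is within $\varepsilon$ of the arc from $-\infty$ to the periodic slope. At each entrance at $C$ it then lies between $-0.01$ and the periodic slope plus $\varepsilon$. The rest of the argument is unchanged, using the backward half of item 3 in Lemma \ref{open}.\ \ \ $\square$

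\section{Integrable metrics on closed surfaces}

\label{S6}

We can now prove the main result of the paper.

\begin{theorem}
\label{main}Every closed connected surface $Q$ has a $C^{\infty}$ Riemannian metric whose geodesic flow admits a $C^{\infty}$ first integral $F:T^{\ast}Q\rightarrow\mathbb{R}$ such that $dH\wedge dF\neq0$ on an open and dense set. This flow has positive topological entropy.
\end{theorem}

\emph{Proof.} Let $U_{1},U_{2},\ldots$ be a basis of nonempty open sets for the interior of $\mathcal{A}$. Start with the basic metric. At the $n$-th stage, do nothing if $U_{n}$ meets an existing island, and apply Theorem \ref{step} otherwise. Choose the depths and the modifications as Theorem \ref{real} requires. That theorem then gives one smooth metric which realizes all the changes.

The islands of a given stage lie in all the later hidden sets, so no later change affects them. Thus they are islands of the final metric, and their union is dense in $\mathcal{A}$. It follows that their invariant tori are dense in the set of unit vectors whose orbit has a passage. By the last claim of Theorem \ref{real}, the images of the compact complete solutions are dense in the unit cotangent bundle.

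Proposition \ref{dual} gives a first integral $F_{1}$ on this bundle, with $dF_{1}\neq0$ on an open and dense set. Extend it to be constant along the rays of $T^{\ast}Q$, and put $F=e^{-1/H}F_{1}$, with $F=0$ on the zero section. This function has the required properties.

The metric is still hyperbolic outside the caps. Consider the geodesics whose cutting sequence in the Farey tessellation has all its partial quotients equal to $1$ or $2$. They never reach a cap, and they form a compact invariant set of positive topological entropy \cite{ser}.\ \ \ $\square$

\bigskip

For a product metric, the energies and the integrals of the factors are in involution. So we have the following consequence, where complete integrability in dimension $n$ means $n$ smooth integrals in involution, independent on an open and dense set.

\begin{corollary}
Every finite product of closed surfaces and circles has a smooth metric with completely integrable geodesic flow. In particular, in every dimension $n\geq2$ such a flow exists on a closed manifold whose fundamental group contains a nonabelian free group.
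\end{corollary}

\section{Final comments and future work}

We have shown that the topology of a closed surface does not obstruct smooth integrability, and that in two degrees of freedom smooth integrability of a geodesic flow is compatible with positive topological entropy. The critical set of our integral contains a horseshoe, which is consistent with the tameness hypotheses in \cite{bia,pat,tai}. Two problems remain.

\textbf{Full measure.} Our islands are very thin, and we have not shown that $H$ and $F$ are independent almost everywhere. That stronger property would force the Liouville entropy to vanish. It seems to need a different mechanism, since our induction is based on keeping hyperbolicity outside the islands.

\textbf{Higher dimensions.} It is natural to ask whether every closed manifold has a smoothly integrable geodesic flow. In dimension $n$, a lens map depends on a function of $2n-2$ variables, while a metric depends on functions of $n$ variables. So the realization argument of Section \ref{S3} is special to surfaces.

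\end{document}
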